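\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}{\sc Lemma}[section]
\newtheorem{remark}{\sc Remark}
\def\T{\mathbb T}
\def\cL{\mathcal L}
\def\cU{\mathcal U}
\def\cW{\mathcal W}
\def\cP{\mathcal P}
\def\ep{\varepsilon}
\def\p{\partial}

\title[Singularity formation for unstable thin layers]
{Finite-time singularity formation from the classical instabilities of a thin inviscid layer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the two-phase incompressible Euler equations with surface tension when one fluid forms a thin periodic layer on a wall, in planar or axisymmetric geometry. We prove that the Rayleigh--Taylor, Kelvin--Helmholtz and Rayleigh--Plateau instabilities of such a layer end in a finite-time singularity of the full equations.

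Every perturbation with small excess length and small vorticity which lowers the energy breaks down in finite time. This includes arbitrarily small analytic perturbations of the flat interface. No reflection symmetry is assumed, and the interface is free to overturn. Slightly above the energy of the flat state, a solution can only survive by remaining close to that state. As a consequence, a generic irrotational perturbation of size $\delta$ breaks down before the time $\lambda^{-1}\log(1/\delta)+O(1)$, where $\lambda$ is the linear growth rate.
\end{abstract}

\maketitle

\section{Introduction}

Surface tension makes the vortex sheet problem locally well-posed \cite{Am,ChCoSh,ShZe,La}, but it does not remove the long-wave instabilities of a flat interface. A basic question is what these instabilities lead to. The computations of Hou, Lowengrub and Shelley \cite{HLS} for the Kelvin--Helmholtz problem, and of Pugh and Shelley \cite{PuSh} for thin jets, point to a singularity in finite time. The rigorous results we know of describe the departure from a small neighborhood of the equilibrium, as Shao and Yang \cite{ShYa} do for the capillary jet, or give growth as $t\to\infty$, as Alazard and Zuily \cite{AlZu} do for the one-phase Rayleigh--Taylor problem.

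Singularities are known in other situations. A single fluid can splash onto itself \cite{CCFGG,CoSh14}, and a cavity can collapse \cite{LuYa}. For two fluids, a splash with bounded norms is impossible \cite{FIL,CoSh16}. The first breakdown theorem for two fluids with surface tension is due to Coutand \cite{Co}: a small symmetric drop, released near the bottom of a container of lighter fluid, cannot stay smooth forever. His argument is driven by the unbalanced weight of the drop, and it uses the fact that the place where the fluid gets squeezed is known in advance. Neither is available near an equilibrium.

In this paper we prove that the three classical interfacial instabilities do end in a singularity, provided that one of the two layers is thin.

The fluids fill $\Sigma=\T\times(0,H)$, where $\T=\mathbb R/2\pi\mathbb Z$, with coordinates $(x,y)$ and volume element $d\mu=m\,dx\,dy$, where $m=1+\kappa y>0$ on $[0,H]$. The case $\kappa=0$ is the planar problem. The cases $\kappa=\pm1/R$ are three-dimensional axisymmetric flows without swirl, outside or inside a cylinder of radius $R$. The layer $\Omega^-$ along the floor $y=0$ has density $1$ and volume $2\pi\ep$. The other fluid $\Omega^+$ has density $\rho\ge0$ and slides over it with velocity $U$. We denote the surface tension by $\sigma>0$ and the gravity by $g\in\mathbb R$, and we set $G=(1-\rho)g$. For small $\ep$, the stability of the flat interface is decided by the numbers
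\begin{equation}\label{Vk}
V_k=\sigma(k^2-\kappa^2)+G-\rho U^2b_k\,,\qquad k\in\mathbb Z\setminus\{0\}\,,
\end{equation}
where $b_k=|k|\coth(|k|H)$ if $\kappa=0$ (see (\ref{bk}) in general). The terms $G$ (when negative), $-\rho U^2b_k$ and $-\sigma\kappa^2$ produce the Rayleigh--Taylor, Kelvin--Helmholtz and Rayleigh--Plateau instabilities respectively. We fix $\sigma,\rho,g,U,H,\kappa$, and assume that no mode is neutral and that some mode is unstable:
\begin{equation}\label{hyp}
V_k\ne0\ \text{ for all }k\neq0\,,\qquad \cU:=\{k;\ V_k<0\}\ne\emptyset\,.
\end{equation}

The paper is organized as follows.

Sections \ref{s2} to \ref{s4} present the equations and the following four quantities:
\begin{itemize}
\item $E$, the conserved energy minus that of the flat state;
\item $\cL(t)$, the excess length of the interface $\Gamma(t)$, equal to $|\Gamma(t)|-2\pi$ if $\kappa=0$;
\item $N(t)$, the sum of $\sigma\cL(t)$ and of the kinetic energy of the perturbation;
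\item $\cW$, a conserved measure of the vorticity, which is zero for irrotational flows.
\end{itemize}
We denote by $T_{max}$ the maximal time of existence of a smooth solution. The interface is only required to be an embedded curve, so that overturning is not counted as a singularity. Sections \ref{s5} and \ref{s6} study the energy of such curves. Sections \ref{s7} to \ref{s9} derive a differential inequality for a moment of the velocity on the floor, from which we obtain our main result.

\begin{theorem}\label{th1}
Assume (\ref{hyp}). There exist $\ep_0,C_0,C>0$ such that, for $0<\ep<\ep_0$, every smooth solution with
$$\cL(0)\le\ep\qquad\text{and}\qquad E_*:=E+C_0\cW<0$$
satisfies
\begin{equation}\label{life}
T_{max}\le\frac{C}{\sqrt\ep}\,\log\Big(2+\frac{\ep^2}{|E_*|}\Big)\,.
\end{equation}
In particular, let $k\in\cU$ and $0<\delta<\ep$. Let the layer be initially at rest below the curve $y+\kappa y^2/2=\ep+\delta\cos kx$, with an irrotational flow above it. Then $T_{max}\le C\ep^{-1/2}\log(2\ep/\delta)$.
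\end{theorem}

The amplitude $\delta$ is independent of $\ep$. Singular solutions therefore start in every $H^s$ neighborhood of the equilibrium. In Section \ref{s10} we go above the energy threshold.

\begin{theorem}\label{th2}
There exist $c,C>0$ such that, if $0<\ep<\ep_0$, $\cL(0)\le\ep$ and $0\le E_*\le\ep^2$, then:\hfill\break
\noindent 1) either $T_{max}<\infty$,\hfill\break
\noindent 2) or $N(t)\le C\big(E_*+\ep^2e^{-c\sqrt\ep\,t}\big)$ for all $t\ge0$.
\end{theorem}

In Section \ref{s11} we show that, for small perturbations, the first case is the generic one. For $k\in\cU$ and small $\ep$, the classical dispersion relation (\ref{disp}) has two roots $\Lambda_k^\pm$ with real parts $\pm\lambda_k$, where $\lambda_k\sim|k|\sqrt{\ep|V_k|}$. Let $\lambda=\max_{\cU}\lambda_k$, and let $\eta_k(t)$ be the Fourier coefficients of the thickness of the layer. Then $\eta_k'-\Lambda_k^-\eta_k$ is the component of the perturbation along the growing mode.

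\begin{theorem}\label{th3}
Fix $0<\ep<\ep_0$ and $\vartheta>0$. There exist $\delta_0,C>0$ with the following property. Consider a smooth irrotational solution with $N(0)=\delta^2$, where $0<\delta<\delta_0$. If
$$|\eta_k'(0)-\Lambda_k^-\eta_k(0)|\ge\vartheta\delta$$
for some $k\in\cU$ with $\lambda_k=\lambda$, then
$$T_{max}\le\frac1\lambda\log\frac1\delta+C\,.$$
\end{theorem}

There is no condition here on the sign of the energy. Every small multiple of a given profile breaks down, unless that profile has no component along the fastest growing modes.

Section \ref{s12} records a weaker conclusion which holds at any depth.

\begin{theorem}\label{th4}
Consider two fluids with periodic velocity potentials between flat walls, in dimension two or three, with arbitrary depths. If $E<0$, the solution cannot remain smooth, with an interface which is a graph, beyond the time $C|E|^{-1/2}$.
\end{theorem}

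\begin{remark}
The instability assumption is sharp. If all the $V_k$ are positive, then (\ref{coer}) shows that the flat state is stable in the norm $N$ for as long as the solution exists. Some restriction on the depth should also be expected in Theorem \ref{th1}, since weakly nonlinear theory predicts that the Kelvin--Helmholtz instability can saturate in deep fluids \cite{Dr}.
\end{remark}

\begin{remark}
As in \cite{Co}, we do not determine the shape of the singularity. It is a loss of regularity or a contact. Contact with the floor forces $\int_0^{T_{max}}\|\nabla u\|_{L^\infty(\Omega^-)}dt=\infty$, because the segment below a lowest point of $\Gamma$ lies in $\Omega^-$. For two fluids in the plane, self-contact is also known to require a blow-up \cite{FIL,CoSh16,Co}. When $\rho=0$ we do not rule out a splash.
\end{remark}

We owe to \cite{Co} the observation that the Euler equations along a wall generate a Riccati term. That term also appears in the identities of Benjamin and Olver \cite{BeOl}, and in the virial identity of \cite{AlZu}, on which Theorem \ref{th4} rests. The use of negative energy goes back to Levine \cite{Le}, and Theorem \ref{th2} is in the spirit of Nakanishi and Schlag \cite{NaSc}.

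The virial argument fails once the interface folds, because the potential in an almost detached droplet is not controlled by the energy. Our new ingredient is a functional which sees the potential only on the floor, through a weight that depends on the solution. This weight is the low-frequency part of the thickness, with the unstable modes slightly amplified. The Riccati term then has the wrong sign only where the layer is thick. There, surface tension shields the floor: the energy pays for folds of length $O(\ep^2)$ only, whereas the depth is of order $\ep$.

\section{The vortex sheet problem with surface tension}\label{s2}

The interface $\Gamma(t)\subset\Sigma$ is an embedded closed curve which winds once around $\T$. It separates $\Omega^-(t)$, adjacent to $y=0$, from $\Omega^+(t)$. Its unit tangent $\tau$ is oriented so that $n=(-\tau_2,\tau_1)$ points into $\Omega^+$. With $\rho^-=1$ and $\rho^+=\rho$, the equations are
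\begin{subequations}\label{euler}
\begin{align}
\rho^\pm(u_t+u\cdot\nabla u)+\nabla p&=-\rho^\pm(0,g)&&\text{in }\Omega^\pm(t)\,,\\
\operatorname{div}(mu)&=0&&\text{in }\Omega^\pm(t)\,,\\
p^--p^+&=\sigma\big(-n\cdot\nabla_\tau\tau+\kappa n_2/m\big)&&\text{on }\Gamma(t)\,,\label{jump}\\
u^-\cdot n&=u^+\cdot n&&\text{on }\Gamma(t)\,,\\
u_2&=0&&\text{for }y\in\{0,H\}\,,
\end{align}
\end{subequations}
and $\Gamma(t)$ moves with normal velocity $u^-\cdot n$. If $\rho=0$, then $\Omega^+$ is a void at uniform pressure, and all terms carrying a factor $\rho$ are omitted.

A solution is called smooth if $\Gamma(t)$ is of class $C^2$ and depends on $t$ in a $C^1$ way, and if $u$ and $p$ are $C^1$ in $(x,y,t)$ up to the boundary of each phase. All our arguments are a priori estimates for such solutions.

The velocity on the floor, $a(x,t)=u_1(x,0,t)$, satisfies
\begin{equation}\label{floor}
a_t+\p_x\Big(\frac{a^2}2+p(x,0,t)\Big)=0\,.
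\end{equation}
Its mean is thus conserved, and we work in the Galilean frame in which this mean is zero. Then $a=\varphi_x$, with $\varphi$ periodic and of mean zero. The mean of $u_1$ on $y=H$ is conserved for the same reason, and this is the number $U$. We set $v=u-(U,0)$ in $\Omega^+$.

\section{Notations}\label{s3}

We write $\|\cdot\|$ for the norm of $L^2(\T)$, and $f=\sum f_ke_k$ with $e_k=e^{ikx}/\sqrt{2\pi}$. Sums without a stated range are over $k\ne0$. Until Section \ref{s10}, constants do not depend on $\ep$ or on the solution, and $o(1)$ denotes a quantity which tends to zero with $\ep$, uniformly in the solution. The number $\ep_0$ will be decreased a finite number of times.

Let $Y(y)=y+\kappa y^2/2$, so that $d\mu=dx\,dY$. The flat interface is $\{Y=\ep\}=\{y=d\}$. If $\Omega^-_x$ is the vertical section of $\Omega^-$ above $x$, we define the thickness and the flux by
$$h(x)=\int_{\Omega_x^-}m\,dy\,,\qquad \eta=h-\ep\,,\qquad q(x)=\int_{\Omega^-_x}u_1m\,dy\,.$$
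The function $\eta$ has mean zero. For $k\ne0$ we have $\eta_k=\int_{\Omega^-}\bar e_k\,d\mu$, and therefore
\begin{equation}\label{mass}
|\eta_k|\le\sqrt{2\pi}\,\ep\,,\qquad \eta_k'=-ikq_k\,.
\end{equation}

For $k\ne0$, let $\theta_k(y)$ solve
$$(m\theta_k')'=k^2m\theta_k\,,\qquad\theta_k'(0)=1\,,\quad\theta_k'(H)=0\,.$$
Then $\psi_k=m\theta_k'$ solves $(\psi_k'/m)'=k^2\psi_k/m$, with $\psi_k(0)=1$ and $\psi_k(H)=0$. It follows that $\theta_k'>0>\theta_k$ on $[0,H)$. We define
\begin{equation}\label{bk}
b_k=-k^2\theta_k(0)=\int_0^H\big(\psi_k'^2+k^2\psi_k^2\big)\frac{dy}m\,.
\end{equation}
Since $\psi_k$ minimizes this integral, comparison with $(1-|k|y/H)_+$ gives $0<b_k\le C|k|$. Hence $\cU$ is finite and, by (\ref{hyp}),
\begin{equation}\label{gap}
k^2\le C|V_k|\qquad\text{for all }k\ne0\,.
\end{equation}

\section{Conservation of energy}\label{s4}

Let
$$\cL=\int_\Gamma m(1-\tau_1)\,dl\,,\qquad K=\frac12\int_{\Omega^-}|u|^2d\mu\,,\qquad N=K+\frac\rho2\int_{\Omega^+}|v|^2d\mu+\sigma\cL\,.$$
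For periodic functions $A$ and $B$, Green's formula reads
\begin{equation}\label{green}
\int_\Gamma A\,dx+B\,dy=\int_{\Omega^-}(A_y-B_x)\,dx\,dy+\int_\T A(x,0)\,dx\,.
\end{equation}
In particular $\int_\Gamma m\,dl=\cL+2\pi+\int_{\Omega^-}(\kappa/m)\,d\mu$. The total energy
$$\sum_\pm\rho^\pm\int_{\Omega^\pm}\Big(\frac{|u|^2}2+gy\Big)d\mu+\sigma\int_\Gamma m\,dl$$
is conserved, as is the volume of each phase. After subtracting its value for the flat state, we find the conserved quantity
\begin{equation}\label{energy}
E=N+\rho U\int_{\Omega^+}v_1\,d\mu+\cP\,,
\end{equation}
where
$$\cP=\int_\Sigma\big(P(y)-P(d)\big)\big(1_{\Omega^-}-1_{y<d}\big)\,d\mu\,,\qquad P(y)=Gy+\frac{\sigma\kappa}m\,.$$
Note that $P'=G-\sigma\kappa^2/m^2$, so that $V_k=\sigma k^2+P'(0)-\rho U^2b_k$.

Finally, let $\omega=\p_xu_2-\p_yu_1$ in each phase. Since $\omega/m$ is transported by the flow, the quantity
$$\cW=\rho|U|\int_{\Omega^+}\Big|\frac\omega m\Big|\,d\mu+\ep\int_{\Omega^-}\Big|\frac\omega m\Big|^2d\mu$$
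is conserved as well. If $U=0$, it places no restriction on the vorticity of the upper fluid.

\section{Comparison of the interface with a graph}\label{s5}

In this section the time is fixed, $\ep$ is small, and $\cL\le2\ep$.

\begin{lemma}\label{geom}
There are functions $f>0$ and $r\ge0$ on $\T$, with Lipschitz constants at most $C$, such that
\begin{equation}\label{band}
\Gamma\subset\{|Y-f(x)|\le r(x)\}\,,\qquad |h-f|\le r\,,
\end{equation}
and
\begin{gather}
\|f'\|^2\le(2+C\sqrt\ep)\cL\,,\qquad\|f-\ep\|_{L^\infty}\le C\sqrt\cL\,,\label{fest}\\
\|r\|_{L^\infty}\le C\cL\,,\qquad\|r\|\le C\cL^{3/2}\,,\qquad\|r'\|\le C\sqrt\cL\,.\label{rest}
\end{gather}
Moreover,
\begin{equation}\label{pot}
\cP=\frac{P'(0)}2\sum|f_k|^2+O(\sqrt\ep\,\cL)\,.
\end{equation}
\end{lemma}

\begin{proof}
We parameterize $\Gamma$ by $(x(\alpha),y(\alpha))$, $\alpha\in\T$, with constant speed $\ell=|\Gamma|/2\pi$ and $x(0)=0$. Since $|x'-1|\le(\ell-x')+(\ell-1)$, we have
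$$|x(\alpha)-\alpha|\le\Delta:=2(|\Gamma|-2\pi)\le C\cL\,.$$
We set
$$f(\alpha)=Y(y(\alpha))\,,\qquad r(x)=\int_{x-\Delta}^{x+\Delta}|f'|\,.$$
Then $|f'|\le C$, and $\tau_2^2\le2(1-\tau_1)$ gives
$$\|f'\|^2=\ell\int_\Gamma m^2\tau_2^2\,dl\le2\ell\,(\max_\Gamma m)\,\cL\,.$$
The volume constraint forces $\Gamma$ to meet $\{Y=\ep\}$, so that $|f-\ep|\le C\sqrt\cL$. Thus $y\le C\sqrt\ep$ on $\Gamma$, and (\ref{fest}) follows. The bounds (\ref{rest}) follow from $r\le C\Delta$, $\|r\|\le2\Delta\|f'\|$ and $\|r'\|\le2\|f'\|$.

Next, $|f(\alpha)-f(x(\alpha))|\le r(x(\alpha))$, which is the inclusion in (\ref{band}). A point below this band is joined to the floor by a vertical segment which avoids $\Gamma$, so it lies in $\Omega^-$. Likewise a point above the band lies in $\Omega^+$. This gives $|h-f|\le r$.

On the support of the integrand of $\cP$ we have $|Y-\ep|\le C\sqrt\cL$ and
$$P(y)-P(d)=\big(P'(0)+O(\sqrt\ep)\big)(Y-\ep)\,.$$
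Replacing $\Omega^-$ by $\{Y<f\}$ costs $O(\sqrt\cL\,\|r\|)=O(\cL^2)$. Hence $\cP=\frac12P'(0)\|f-\ep\|^2+O(\sqrt\ep\cL)$. The mean of $f-\ep$ is that of $f-h$, which is $O(\cL^{3/2})$. This proves (\ref{pot}).
\end{proof}

We next bound the energy that a folded interface can draw from the shear. The constant in the leading term must be the exact one.

\begin{lemma}\label{shear}
If $\rho>0$, then
$$\Big|\int_{\Omega^+}v_1\,d\mu\Big|\le\Big(\int_{\Omega^+}|v|^2d\mu\Big)^{1/2}\Big(\sum b_k|f_k|^2+o(1)\cL\Big)^{1/2}+C\|\omega\|_{L^1(\Omega^+)}\,.$$
\end{lemma}

\begin{proof}
For an integer $\nu\ge1$, let
$$\Psi_0=f_0e_0+\sum_{0<|k|\le\nu}f_k\,\psi_k(y)\,e_k(x)\,.$$
This function is constant on $y=H$, and it satisfies
$$\int_\Sigma|\nabla\Psi_0|^2\frac{dx\,dy}m\le\sum b_k|f_k|^2\,,\qquad\|\nabla\Psi_0\|_{C^1}\le C_\nu\sqrt\cL\,.$$
Let $y=\bar y(x)$ be the upper edge $Y=f+r$ of the band (\ref{band}). It is uniformly Lipschitz, and $\|\bar y\|_{L^\infty}+\|\bar y'\|\le C\sqrt\ep$. The trace of $Y-\Psi_0$ on this curve is
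$$\xi=r+\sum_{|k|>\nu}f_ke_k+\big(\Psi_0(x,0)-\Psi_0(x,\bar y(x))\big)\,.$$
We estimate the first term by interpolation in (\ref{rest}), the second by (\ref{fest}), and the third in $H^1$. This gives
$$\|\xi\|_{H^{1/2}(\T)}\le\big(C\nu^{-1/2}+C_\nu\sqrt\ep\big)\sqrt\cL\,.$$
We let $\nu$ tend to infinity slowly as $\ep\to0$, so that the right-hand side is $o(1)\sqrt\cL$ and $|\Psi_0|\le C$. By flattening $\bar y$ and truncating, we extend $\xi$ to a function $\Psi_1$ on $\{y>\bar y\}$ which vanishes on $y=H$, with $|\Psi_1|\le C$ and $\|\nabla\Psi_1\|_{L^2}=o(1)\sqrt\cL$.

Define $\Psi=\Psi_0+\Psi_1$ above $\bar y$, and $\Psi=Y$ below. Then $\Psi\in H^1(\Sigma)$. The part of $\Omega^+$ below $\bar y$ has area $O(\cL^{3/2})$, and $\sum b_k|f_k|^2\le C\cL$. Therefore
$$\int_{\Omega^+}|\nabla\Psi|^2\frac{dx\,dy}m\le\sum b_k|f_k|^2+o(1)\cL\,.$$
The function $S=Y-\Psi$ is bounded by $C$, vanishes for $y\le\bar y$, and is constant on $y=H$, where $v_1$ has mean zero. Integration by parts gives $\int_{\Omega^+}(v_1S_y-v_2S_x)\,dx\,dy=\int_{\Omega^+}S\omega\,dx\,dy$. Since $Y'=m$, this reads
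$$\int_{\Omega^+}v_1\,d\mu=\int_{\Omega^+}(v_1\Psi_y-v_2\Psi_x)\,dx\,dy+\int_{\Omega^+}S\omega\,dx\,dy\,,$$
and we conclude by the Cauchy--Schwarz inequality.
\end{proof}

\section{A lower bound for the energy and choice of initial data}\label{s6}

The next lemma fixes the constant $C_0$ in $E_*=E+C_0\cW$.

\begin{lemma}\label{lower}
There exists $C_0>0$ with the following property. For each $\gamma\in(0,\frac12]$ there is $c_\gamma>0$ such that, if $\ep$ is small enough depending on $\gamma$ and $\cL\le2\ep$, then
\begin{equation}\label{low}
2E_*-\cW\ge(2-\gamma)K+c_\gamma N+\sum\big(V_k-\gamma|V_k|\big)|f_k|^2\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $0<s\le\gamma/2$. By Lemma \ref{shear} and Young's inequality,
$$\rho\int_{\Omega^+}(|v|^2+2Uv_1)\,d\mu\ge s\rho\int_{\Omega^+}|v|^2d\mu-\frac{\rho U^2}{1-s}\sum b_k|f_k|^2-o(1)\cL-C_1\cW\,,$$
with $C_1$ independent of $s$. By (\ref{fest}),
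$$2\sigma\cL\ge2s\sigma\cL+(1-s)\sigma\|f'\|^2-o(1)\cL\,.$$
We insert these two bounds and (\ref{pot}) in (\ref{energy}), and use $b_k\le Ck^2$:
$$2E+C_1\cW\ge2K+2s(N-K)+\sum V_k|f_k|^2-Cs\|f'\|^2-o(1)\cL\,.$$
By (\ref{gap}), we can choose $s$ so that $Cs\|f'\|^2\le\gamma\sum|V_k||f_k|^2$. We then take $\ep$ so small that $o(1)\cL\le sN$. This gives (\ref{low}) with $c_\gamma=s$ and $2C_0=C_1+1$.
\end{proof}

Take $\gamma=\frac12$ in (\ref{low}). Since $|f_k-\eta_k|\le C\cL^{3/2}$, we obtain for small $\ep$, whenever $\cL\le2\ep$,
\begin{equation}\label{coer}
N\le C\max(E_*,0)+C\sum_{k\in\cU}|\eta_k|^2\,.
\end{equation}
From now until the end of Section \ref{s11}, the initial data satisfy
\begin{equation}\label{data}
\cL(0)\le\ep\,,\qquad E_*\le\ep^2\,.
\end{equation}
By (\ref{mass}) and (\ref{coer}), the bound $\cL\le2\ep$ implies $N\le C\ep^2$, and hence $\cL\le\ep$ for small $\ep$. Since $\cL$ is continuous in time, it follows that
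\begin{equation}\label{apriori}
N(t)\le C\ep^2\qquad\text{for all }t\in[0,T_{max})\,.
\end{equation}
Lemma \ref{geom} and the Cauchy--Schwarz inequality then give
\begin{equation}\label{sizes}
\|f'\|+\|h\|_{L^\infty}+\sup_{\Omega^-}y\le C\ep\,,\qquad r\le C\ep^2\,,\qquad\|q\|^2\le C\ep K\,.
\end{equation}

\section{Evolution of the moments of the floor velocity}\label{s7}

Let $w(x,t)$ be a trigonometric polynomial in $x$ of mean zero, of class $C^1$ in $t$. We set $\Theta=\sum w_k\theta_k(y)e_k(x)$, so that
$$\operatorname{div}(m\nabla\Theta)=0\,,\qquad\Theta_y(x,0)=w\,,\qquad\Theta_y(x,H)=0\,.$$
We define
\begin{align}
Q_w&=\int_\T w\varphi\,dx+(1-\rho)\int_{\Omega^-}u\cdot\nabla\Theta\,d\mu\,,\label{Qw}\\
Z&=\sigma\Theta_{xxy}-P'(y)\Theta_y+\rho U^2\Theta_{xx}\,.\notag
\end{align}
By (\ref{Vk}) and (\ref{bk}),
\begin{equation}\label{Z0}
Z(x,0)=-\sum V_kw_ke_k(x)\,.
\end{equation}

\begin{lemma}\label{moment}
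We have
\begin{equation}\label{dQ}
\frac{dQ_w}{dt}=Q_{w_t}-\frac12\int_\T wa^2dx+\int_{\Omega^-}\big(Z-2\rho U\,u\cdot\nabla\Theta_x\big)\,d\mu+\mathcal R\,,
\end{equation}
with $|\mathcal R|\le C\|\Theta\|_{C^2(\Sigma)}N$.
\end{lemma}

\begin{proof}
By (\ref{floor}), and since $w$ has mean zero,
\begin{equation}\label{m1}
\frac d{dt}\int_\T w\varphi\,dx=\int_\T w_t\varphi\,dx-\int_\T w\Big(\frac{a^2}2+p\Big)dx\,.
\end{equation}
To eliminate the pressure, we test the Euler equations in both phases with $\nabla\Theta$. Let $\tilde\rho=\rho^\pm$ in $\Omega^\pm$. The right-hand side of (\ref{jump}) is the first variation of $\sigma\int_\Gamma m\,dl$, and $\int_\Sigma\Theta_y\,d\mu=0$. Hence
\begin{align}
\frac d{dt}\int_\Sigma\tilde\rho\,u\cdot\nabla\Theta\,d\mu={}&\int_\Sigma\tilde\rho\,\big(u\cdot\nabla\Theta_t+\nabla^2\Theta(u,u)\big)\,d\mu+\int_\T wp\,dx\notag\\
&-\sigma\int_\Gamma\big(m\nabla^2\Theta(\tau,\tau)+\kappa\Theta_y\big)\,dl-G\int_{\Omega^-}\Theta_y\,d\mu\,.\label{m2}
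\end{align}

Since $u\cdot n$ is continuous across $\Gamma$, every periodic function $F$ satisfies $\int_{\Omega^+}u\cdot\nabla F\,d\mu=-\int_{\Omega^-}u\cdot\nabla F\,d\mu$. With $F=\Theta$ and $F=\Theta_t$, this shows that the left-hand sides of (\ref{m1}) and (\ref{m2}) add up to $dQ_w/dt$, and that the terms containing $w_t$ and $\Theta_t$ add up to $Q_{w_t}$.

In $\Omega^+$ we have $\nabla^2\Theta(u,u)=\nabla^2\Theta(v,v)+2Uu\cdot\nabla\Theta_x-U^2\Theta_{xx}$. Taking $F=\Theta_x$ and using $\int_\Sigma\Theta_{xx}\,d\mu=0$, we get
$$\int_\Sigma\tilde\rho\,\nabla^2\Theta(u,u)\,d\mu=\rho\int_{\Omega^-}\big(U^2\Theta_{xx}-2Uu\cdot\nabla\Theta_x\big)\,d\mu+O(\|\Theta\|_{C^2}N)\,.$$

It remains to treat the surface term. Each of $|\tau_1^2-\tau_1|$, $|\tau_1\tau_2-\tau_2|$ and $\tau_2^2/2$ is at most $1-\tau_1$. Up to an error $O(\|\Theta\|_{C^2}\cL)$, the integral over $\Gamma$ in (\ref{m2}) therefore equals
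$$\int_\Gamma(m\Theta_{xx}+\kappa\Theta_y)\,dx+2m\Theta_{xy}\,dy=-\int_{\Omega^-}\Big(\Theta_{xxy}+\frac{\kappa^2}{m^2}\Theta_y\Big)d\mu\,.$$
Here we used (\ref{green}) and $\Delta\Theta=-\kappa\Theta_y/m$. Adding (\ref{m1}) and (\ref{m2}) now yields (\ref{dQ}).
\end{proof}

\section{Elliptic estimate under the thick part of the layer}\label{s8}

Let $J_M$ be the convolution with the Fej\'er kernel $F_M$. This kernel is nonnegative with integral $1$, and its symbol $(1-|k|/M)_+$ is nonnegative. For $\gamma\in(0,\frac12]$ and an integer $M\ge\gamma^{-1}\max\cU$, let $J$ be the Fourier multiplier with symbol
$$j_k=(1-\gamma)\Big(1-\frac{|k|}M\Big)_++3\gamma\,1_\cU(k)\,.$$
Then $j_k\le1-\gamma$ if $V_k>0$, while $j_k\ge(1-\gamma)^2+3\gamma\ge1+\gamma$ if $V_k<0$. In both cases,
\begin{equation}\label{sign}
V_k-\gamma|V_k|-j_kV_k\ge0\,.
\end{equation}
Our weight will be $w=J\eta$. The following lemma controls the terms of (\ref{dQ}) which involve the floor velocity.

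\begin{lemma}\label{kin}
One can fix $\gamma$ and $M$ so that, for small $\ep$ and all $t<T_{max}$,
\begin{equation}\label{kinetic}
\int_\T(Jq)\,a\,dx-\frac12\int_\T(J\eta)\,a^2dx\ge\frac\ep4\|a\|^2-\frac32K-\cW\,.
\end{equation}
\end{lemma}

\begin{proof}
In this proof, $C$ does not depend on $\gamma$ or $M$, and $\ep$ is small depending on $M$. Let $X=K+\ep\|a\|^2$. The operator $J-J_M$ has norm at most $C\gamma$ on $L^2$ and on $L^\infty$. By (\ref{sizes}), replacing $J$ by $J_M$ in (\ref{kinetic}) costs at most $C\gamma X$.

\smallskip\noindent{\bf Step 1. A region which the interface cannot enter.}
The Cauchy--Schwarz inequality on the Fourier series gives
$$\|J_Mf-f\|_{L^\infty}\le CM^{-1/2}\|f'\|\le C_2M^{-1/2}\ep\,.$$
We set
$$\beta=\big(J_Mf-(C_2+1)M^{-1/2}\ep\big)_+\,,\qquad D=\{0<y<\beta(x)\}\,.$$
Both $r$ and $Y-y$ are $O(\ep^2)$ when $y=O(\ep)$. Hence (\ref{band}) shows that $D\subset\Omega^-$, and that the vertical sections of $\Omega^-\setminus D$ have length at most $CM^{-1/2}\ep$. Consequently,
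\begin{equation}\label{k1}
\|J_M\eta+\ep-\beta\|_{L^\infty}\le CM^{-1/2}\ep\,,\qquad\Big\|q-\int_0^\beta u_1\,dy\Big\|\le CM^{-1/4}\sqrt{\ep K}\,.
\end{equation}
We also have $\beta\le C\ep$, $|\beta'|\le C_M\ep$ and $|\beta(x)-\beta(x')|\le C\ep|x-x'|^{1/2}$.

\smallskip\noindent{\bf Step 2. The term of the wrong sign.}
In $\Omega^-$ we have the Rellich identity
$$\frac12\p_y(u_1^2-u_2^2)=\p_x(u_1u_2)-\omega u_1+\frac\kappa mu_2^2\,.$$
We multiply it by $\beta-y$ and integrate over $D$:
\begin{equation}\label{rellich}
\frac12\int_\T\beta a^2dx=\int_D\Big(\frac{u_1^2-u_2^2}2+\beta'u_1u_2+(\beta-y)\Big(\omega u_1-\frac\kappa mu_2^2\Big)\Big)dx\,dy\,.
\end{equation}
The right-hand side is at most $K+C_M\sqrt\ep\,(K+\cW)$. With (\ref{k1}), this gives
\begin{equation}\label{k2}
-\frac12\int_\T(J_M\eta)\,a^2dx\ge\frac\ep2\|a\|^2-K-CM^{-1/2}X-C_M\sqrt\ep\,(X+\cW)\,.
\end{equation}

\smallskip\noindent{\bf Step 3. The flux term.}
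Let $\zeta=J_Ma$, so that $\|\zeta\|\le\|a\|$ and $\|\zeta\|_{C^1}\le C_M\|a\|$. We have
$$\int_0^\beta u_1\,dy-\beta a=\int_0^\beta(\beta-y)\,\p_yu_1\,dy\,,\qquad\p_yu_1=\p_xu_2-\omega\,.$$
An integration by parts in $x$ therefore yields
$$\int_\T\Big(\int_0^\beta u_1\,dy-\beta a\Big)\zeta\,dx=-\int_D\Big(u_2\,\p_x\big((\beta-y)\zeta\big)+(\beta-y)\zeta\omega\Big)dx\,dy\,.$$
Since $D$ has area $O(\ep)$, the right-hand side is bounded in absolute value by
$$C_M\ep^{3/2}\|a\|\big(\sqrt K+\|\omega\|_{L^2(\Omega^-)}\big)\le C_M\sqrt\ep\,(X+\cW)\,.$$
Next, by symmetry of the kernel,
\begin{align*}
\int_\T\beta a\,\zeta\,dx={}&\int_\T\sqrt\beta\,a\;J_M(\sqrt\beta\,a)\,dx\\
&+\frac12\iint F_M(x-x')\big(\sqrt{\beta(x)}-\sqrt{\beta(x')}\big)^2a(x)a(x')\,dx\,dx'\,.
\end{align*}
The first term is nonnegative. In the second, the square is at most $|\beta(x)-\beta(x')|\le C\ep|x-x'|^{1/2}$, and $\int F_M(x)|x|^{1/2}dx\le CM^{-1/2}$. The second term is thus at least $-CM^{-1/2}\ep\|a\|^2$. Using (\ref{k1}) again, we find
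\begin{equation}\label{k3}
\int_\T(J_Mq)\,a\,dx=\int_\T q\zeta\,dx\ge-CM^{-1/4}X-C_M\sqrt\ep\,(X+\cW)\,.
\end{equation}

By (\ref{k2}) and (\ref{k3}), the left-hand side of (\ref{kinetic}) is at least
$$\frac\ep2\|a\|^2-K-C(\gamma+M^{-1/4})X-C_M\sqrt\ep\,(X+\cW)\,.$$
It suffices to choose $\gamma$ small, then $M$ large, and then $\ep$ small.
\end{proof}

\section{Finite-time singularity formation below the energy of the flat state}\label{s9}

The numbers $\gamma$ and $M$ are now fixed, and constants may depend on them. We apply Lemma \ref{moment} with $w=J\eta$, and write $Q=Q_{J\eta}$. Only finitely many modes are involved, and $w_t=-\p_xJq$ by (\ref{mass}). Hence
$$\|\Theta\|_{C^4}\le C\sqrt\cL\le C\ep\,,\qquad\|\nabla\Theta_t\|_{L^\infty}+\int_{\Omega^-}|u|\,d\mu\le C\sqrt{\ep K}\,.$$
It follows that
$$Q_{w_t}=\int_\T(Jq)\,a\,dx+O(\ep K)\,,\qquad\Big|\int_{\Omega^-}u\cdot\nabla\Theta_x\,d\mu\Big|+|\mathcal R|\le C\sqrt\ep\,N\,.$$

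The function $Z$ has mean zero on each horizontal line, so $\int_{\Omega^-}Z\,d\mu=\int_\Sigma Z\,(1_{\Omega^-}-1_{y<d})\,d\mu$. The last integrand is supported in a set of area $O(\sqrt\cL)$, on which $y\le C\ep$. By (\ref{Z0}), and since $|f_k-\eta_k|\le C\cL^{3/2}$,
$$\int_{\Omega^-}Z\,d\mu=\int_\T\eta\,Z(x,0)\,dx+O(\ep\cL)=-\sum j_kV_k|f_k|^2+O(\ep\cL)\,.$$
Together with Lemma \ref{kin}, these estimates give
$$Q'\ge\frac\ep4\|a\|^2-\frac32K-\cW-\sum j_kV_k|f_k|^2-C\sqrt\ep\,N\,.$$
We add (\ref{low}) and use (\ref{sign}). For small $\ep$, we obtain
\begin{equation}\label{main}
Q'+2E_*\ge c\,\mathcal D\,,\qquad\text{where}\quad\mathcal D=N+\ep\|a\|^2\,.
\end{equation}

On the other hand, (\ref{Qw}) and $\|\varphi\|\le\|a\|$ give
$$|Q|\le C\sqrt\cL\,\big(\|a\|+\sqrt{\ep K}\big)\le C\sqrt{\cL\mathcal D/\ep}\,.$$
Since $\cL\le C\min(\mathcal D,\ep^2)$, the variable $z=\ep^{-3/2}Q$ satisfies
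\begin{equation}\label{zD}
|z|+z^2\le C\ep^{-2}\mathcal D\,.
\end{equation}
In the time variable $s=\sqrt\ep\,t$, and with $\mathcal E=E_*/\ep^2$, (\ref{main}) and (\ref{zD}) give our differential inequality:
\begin{equation}\label{riccati}
\frac{dz}{ds}\ge c_0\Big(\frac N{\ep^2}+|z|+z^2\Big)-2\mathcal E\,,\qquad c_0>0\,.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th1}]
The function $z$ is finite and of class $C^1$ as long as the solution is smooth. If $\mathcal E<0$, (\ref{riccati}) implies
$$\sqrt\ep\,T_{max}\le\int_{-\infty}^\infty\frac{dz}{c_0(|z|+z^2)+2|\mathcal E|}\le C\log\Big(2+\frac1{|\mathcal E|}\Big)\,,$$
which is (\ref{life}).

For the particular data of the theorem, we have $K=\cW=0$ and $\cL\le C\delta^2\le\ep$. A direct expansion gives
$$\sigma\cL+\cP=\frac{\pi\delta^2}2\big(\sigma k^2+P'(0)+O(\ep)\big)\,.$$
The upper flow is irrotational and tangent to the boundary of $\Omega^+$. It therefore minimizes $\int_{\Omega^+}(\frac12|v|^2+Uv_1)\,d\mu$ among the fields $v=\nabla\Phi$ with $\Phi$ periodic. For the competitor $\Phi=-U\delta k\,\theta_k(y)\sin kx$ we have
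$$\int_\Sigma|\nabla\Phi|^2d\mu=\pi\delta^2U^2b_k\,,\qquad\int_{\Omega^+}\Phi_x\,d\mu=-\int_{\Omega^-}\Phi_x\,d\mu=-\pi\delta^2Ub_k+O(\ep\delta^2)\,.$$
Thus $E\le\frac12\pi\delta^2(V_k+C\ep)\le-c\delta^2$ for small $\ep$, and (\ref{life}) gives the stated bound.
\end{proof}

\section{Solutions which exist for all time}\label{s10}

Suppose that $\mathcal E\ge0$, and that $z(s_0)>4\mathcal E/c_0$ for some $s_0$. By (\ref{riccati}), $z$ is then increasing after $s_0$, with $dz/ds\ge\frac{c_0}2(z+z^2)$. Therefore
\begin{equation}\label{exit}
\sqrt\ep\,T_{max}\le s_0+\frac2{c_0}\log\Big(1+\frac1{z(s_0)}\Big)\,.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th2}]
Assume that $T_{max}=\infty$. By (\ref{exit}), we have $z\le4\mathcal E/c_0$ at all times. The function $\tilde z=-z-2\mathcal E/c_0$ satisfies $d\tilde z/ds\le-c_0(\tilde z+\tilde z^2)$ wherever it is positive, so that $\tilde z(s)\le(e^{c_0s}-1)^{-1}$. Hence $|z(s)|\le C(\mathcal E+e^{-c_0s})$ for $s\ge1$. Integrating (\ref{riccati}), we find
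$$\int_s^{s+1}N\,ds'\le C\big(E_*+\ep^2e^{-c_0s}\big)\qquad\text{for }s\ge1\,.$$
For $k\in\cU$ we have $|\eta_k|^2\le C\cL$ and, by (\ref{mass}) and (\ref{sizes}), $|d\eta_k/ds|^2\le CK$. It follows that $|\eta_k(s)|^2\le C\int_s^{s+1}N\,ds'$. The conclusion now follows from (\ref{coer}) for $s\ge1$, and from (\ref{apriori}) for $s\le1$.
\end{proof}

\section{Finite-time singularity formation for generic small perturbations}\label{s11}

Let $\chi_k$ solve $(m\chi_k')'=k^2m\chi_k$, with $\chi_k(0)=1$ and $\chi_k'(0)=0$. We set
$$A_k^-=\frac{\chi_k(d)}{\chi_k'(d)}>0\,,\qquad A_k^+=-\frac{\theta_k(d)}{\theta_k'(d)}>0\,,\qquad A_k=A_k^-+\rho A_k^+\,.$$
If $\kappa=0$, then $A_k^-=\coth(kd)/k$ and $A_k^+=\coth(k(H-d))/k$. The dispersion relation of the flat state is
\begin{equation}\label{disp}
A_k^-\Lambda^2+\rho A_k^+(\Lambda+ikU)^2+\sigma k^2+P'(d)=0\,.
\end{equation}
Its roots are $\Lambda_k^\pm=\pm\lambda_k-i\rho kUA_k^+/A_k$, where
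$$A_k\lambda_k^2=\rho k^2U^2\frac{A_k^-A_k^+}{A_k}-\sigma k^2-P'(d)\,.$$
As $\ep\to0$, we have $A_k^-\sim1/(\ep k^2)$ and $k^2A_k^+\to b_k$, so that $\lambda_k^2\sim-\ep k^2V_k$. We take $\ep_0$ small enough that $\lambda_k>0$ for all $k\in\cU$.

\begin{proof}[Proof of Theorem \ref{th3}]
Here $\ep$ is fixed, and constants may depend on it. By (\ref{energy}), (\ref{pot}) and Lemma \ref{shear}, we have $|E_*|=|E|\le C\delta^2$. Thus (\ref{data}) holds for small $\delta$, and (\ref{coer}) gives
\begin{equation}\label{Nxi}
N(t)\le C\delta^2+C\sum_{k\in\cU}|\eta_k(t)|^2\,.
\end{equation}

\smallskip\noindent{\bf Step 1. The unstable modes follow the linear theory while $N$ is small.}
Consider a time at which $N$ is small. Then $\Gamma\subset\{|y-d|\le C\sqrt N\}$, and (\ref{rellich}) with $\beta=d/2$ gives
\begin{equation}\label{aN}
\|a\|^2\le CN\,.
\end{equation}
In the strip $y<d-C\sqrt N$, the velocity is the gradient of a periodic potential whose $k$-th Fourier coefficient is $\varphi_k\chi_k(y)$. The rest of $\Omega^-$ has area $O(\sqrt N)$, so the integral of $|u|$ over it is $O(N^{3/4})$. Let $k\in\cU$ and $\alpha_k=m(d)\chi_k'(d)$. For any fixed smooth function $F(y)$, the equation for $\chi_k$ then gives the first of the two formulas
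\begin{align*}
\int_{\Omega^-}u\cdot\nabla(F\bar e_k)\,d\mu&=F(d)\,\alpha_k\varphi_k+O(N^{3/4})\,,\\
\int_{\Omega^-}F\bar e_k\,d\mu&=F(d)\,\eta_k+O(N)\,.
\end{align*}
The second holds because the strip contributes nothing to the integral of $(F-F(d))\bar e_k$. Taking $F=1$ in the first formula, we get $\eta_k'=\alpha_k\varphi_k+O(N^{3/4})$.

We now define $\pi_k=Q_{\bar e_k}/(\theta_k'(d)A_k)$. The Wronskian identity $m(\chi_k\theta_k'-\chi_k'\theta_k)=1$ gives
$$1+(1-\rho)\alpha_k\theta_k(d)=\alpha_k\theta_k'(d)A_k\,,$$
so that $\pi_k=\alpha_k\varphi_k+O(N^{3/4})$. We apply Lemma \ref{moment}, which is linear in $w$, with $w=\bar e_k$. Using (\ref{aN}), we obtain
\begin{align*}
\eta_k'-\pi_k&=O(N^{3/4})\,,\\
A_k\pi_k'+2i\rho kUA_k^+\pi_k+\big(\sigma k^2+P'(d)-\rho k^2U^2A_k^+\big)\eta_k&=O(N^{3/4})\,.
\end{align*}
The characteristic equation of this system is (\ref{disp}).

Let $\xi=(\eta_k,\pi_k)_{k\in\cU}$. In view of (\ref{Nxi}), we have shown that, as long as $\delta+|\xi|$ is below a fixed small number,
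\begin{equation}\label{ode}
\xi'=\mathcal A\xi+O\big((\delta+|\xi|)^{3/2}\big)\,,\qquad|\xi|^2\le CN\,.
\end{equation}
The matrix $\mathcal A$ is diagonalizable with eigenvalues $\Lambda_k^\pm$, so that $|e^{t\mathcal A}|\le Ce^{\lambda t}$ for $t\ge0$. Since $N(0)=\delta^2$, we also have $|\xi(0)|\le C\delta$.

\smallskip\noindent{\bf Step 2. Growth and breakdown.}
We use the bootstrap of Guo and Strauss \cite{GuSt}. As long as $|\xi(t)-e^{t\mathcal A}\xi(0)|\le\delta e^{\lambda t}$ and $\delta e^{\lambda t}$ is small, Duhamel's formula in (\ref{ode}) gives
$$|\xi(t)-e^{t\mathcal A}\xi(0)|\le C\int_0^te^{\lambda(t-t')}(\delta e^{\lambda t'})^{3/2}dt'\le C(\delta e^{\lambda t})^{3/2}\,.$$
By continuity, this bound holds for all $t<T_{max}$ with $\delta e^{\lambda t}\le r_0$, where $r_0\in(0,1)$ does not depend on $\delta$.

Let $k$ be the mode in the statement. The linear flow multiplies $\pi_k-\Lambda_k^-\eta_k$ by $e^{\Lambda_k^+t}$, and $\pi_k(0)=\eta_k'(0)+O(\delta^{3/2})$. After decreasing $r_0$ in terms of $\vartheta$, we thus have, for the same values of $t$,
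$$|\pi_k(t)-\Lambda_k^-\eta_k(t)|\ge\vartheta\delta e^{\lambda t}-C(\delta e^{\lambda t})^{3/2}\ge\frac\vartheta2\,\delta e^{\lambda t}\,.$$

Let $t_*=\lambda^{-1}\log(r_0/\delta)$. If $T_{max}\le t_*$, there is nothing to prove. Otherwise, the last inequality and (\ref{ode}) show that $\int_0^{t_*}N\,dt\ge c_*>0$, with $c_*$ independent of small $\delta$. By (\ref{zD}) and (\ref{aN}), we have $|Q(0)|\le C\delta^2$. Integrating (\ref{main}) then gives, for small $\delta$,
$$Q(t_*)\ge cc_*-C\delta^2(1+t_*)\ge\frac{cc_*}2\,.$$
Since $\mathcal E\le C\delta^2$, the estimate (\ref{exit}) applies at the time $t_*$, with $\mathcal E$ replaced by $\max(\mathcal E,0)$. It yields $T_{max}\le t_*+C$.
\end{proof}

\section{Layers of arbitrary depth}\label{s12}

\begin{proof}[Proof of Theorem \ref{th4}]
Here $\kappa=U=0$ and $x\in\T$ or $x\in\T^2$. The interface is a graph $y=d+\eta(x,t)$ with $\eta$ of mean zero, and $u=\nabla\phi^\pm$ in $\Omega^\pm$. Denoting by $\mathcal K$ the total kinetic energy, we have
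$$E=\mathcal K+\int\Big(\frac G2\eta^2+\sigma\big(\sqrt{1+|\nabla\eta|^2}-1\big)\Big)dx\,.$$
We derive the two-phase version of the virial identity of \cite{AlZu}. Let $\bar p^\pm=p^\pm+\rho^\pm g(y-d)$, and normalize $\phi^-$ so that $\phi^-_t+|u|^2/2+\bar p^-=0$. We have
$$\int\eta\,\phi^-|_\Gamma\,dx=\int_{\Omega^-}\big(\phi^-+(y-d)\phi^-_y\big)\,dx\,dy-d\int_{y=0}\phi^-dx\,.$$
The material derivative of the first integrand on the right is $|u|^2/2+(\phi_y^-)^2-\p_y\big((y-d)\bar p^-\big)$. Therefore
$$\frac d{dt}\int\eta\,\phi^-|_\Gamma\,dx=\int_{\Omega^-}\Big(\frac{|u|^2}2+(\phi_y^-)^2\Big)dx\,dy+\frac d2\int_{y=0}|u|^2dx-\int\eta\,\bar p^-|_\Gamma\,dx\,.$$
The identity for the upper fluid follows by reflection. We set
$$I=\int\eta\,(\phi^--\rho\phi^+)|_\Gamma\,dx\,,\qquad B=\frac d2\int_{y=0}|u|^2dx+\frac{\rho(H-d)}2\int_{y=H}|u|^2dx\,.$$
The jump condition and the inequality $t^2/\sqrt{1+t^2}\le2(\sqrt{1+t^2}-1)$ give
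$$I'\ge\mathcal K+B-\int\Big(G\eta^2+\frac{\sigma|\nabla\eta|^2}{\sqrt{1+|\nabla\eta|^2}}\Big)dx\ge3\mathcal K+B-2E\,.$$

Since $\Gamma$ is a graph, we can compare each potential on $\Gamma$ with its value on the adjacent wall along vertical segments. As $|\eta|\le H$ and $\eta$ has mean zero, the Poincar\'e inequality on the walls then yields $I^2\le C(\mathcal K+B)$. Hence $I'\ge cI^2+2|E|$, and this cannot hold on an interval longer than $\pi/\sqrt{2c|E|}$.
\end{proof}

\end{document}
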